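\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\begin{document}

\title{Denominators and Dimension Vectors of Rigid Presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the denominator conjecture of Fomin and Zelevinsky fails in its weakest forms. Every skew-symmetric cluster algebra can be placed any number of times inside a larger one so that corresponding cluster variables have equal denominators. Hence denominators determine neither cluster variables nor clusters, and in one fixed cluster algebra the number of cluster variables with a given denominator is unbounded. We also disprove the conjecture of Gyoda and Yurikusa that a cluster is determined by its $F$-matrix. As an application, a finite dimensional Jacobian algebra can have arbitrarily many compatible indecomposable rigid presentations whose cokernels have the same dimension vector.
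\end{abstract}

\maketitle

\section{Introduction}

A rigid representation of a quiver has a dense orbit, so it is determined by its dimension vector. This is a basic fact in Kac's theory of general representations \cite{K}. To extend that theory to algebras with relations, Derksen and Fei \cite{DF} replaced representations by projective presentations and dimension vectors by $\delta$-vectors. A rigid presentation is determined by its $\delta$-vector. Their main application was to the Jacobian algebras of \cite{DWZ1,DWZ2}, where cluster monomials give rigid presentations and $\delta$-vectors correspond to $g$-vectors. It is natural to ask whether the older parametrization also survives for these algebras.

In a cluster algebra there are two candidates for the dimension vector, and each comes with a conjecture. The first is the {\em denominator vector}. Fomin and Zelevinsky conjectured that different cluster monomials have different denominator vectors \cite[Conjecture 4.17]{FZ03}, \cite[Conjecture 7.6]{FZ4}. For an acyclic initial quiver, denominator vectors are dimension vectors of rigid representations, and the conjecture holds \cite{CK,RS}. It is also known in rank two \cite{SZ}, in finite type \cite{FG1}, and for certain triangulated surfaces \cite{FG2}. The analogous statement for $g$-vectors is a theorem for all quivers \cite{DWZ2}.

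The second candidate is the {\em $f$-vector}, which records the degrees of the $F$-polynomial. It is the dimension vector of the corresponding representation of the Jacobian algebra. For cluster monomials, $f$-vectors can coincide already on punctured surfaces \cite{Y}. Gyoda and Yurikusa conjectured that the $f$-vectors of a whole cluster, its {\em $F$-matrix}, always determine the cluster, and proved this for surfaces \cite{GY}. For the finer invariant given by the Newton polytope, see \cite{C}.

We will prove that neither candidate determines even a single cluster variable, or a cluster. Our main result is Theorem \ref{T:copies}. Given any quiver $\Sigma$ and any $m$, it provides a cluster algebra with $m$ copies of $\Sigma$ in one seed, such that corresponding cluster variables of the copies have the same denominator vector. This holds with respect to the initial seed and all its neighbours at once. It follows that a cluster can contain any number of variables with the same denominator, and that any number of clusters can have the same list of denominators (Corollary \ref{C:clusters}). In Theorem \ref{T:unbounded} we deduce that the fibres of the denominator map on the cluster variables of a single cluster algebra can be unbounded. Theorem \ref{T:f} disproves the conjecture of Gyoda and Yurikusa. For cluster monomials, the denominator conjecture already fails for the Grassmannian $\Gr(4,8)$ (Proposition \ref{P:Gr}).

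We recall that a counterexample to the denominator conjecture has been attributed to J.~Fei, although we could not confirm a reference. We therefore claim no priority for the bare failure of that conjecture. The subject of this paper is the general construction and the stronger statements above. The construction uses standard tools: the max-plus recursion for denominators \cite{FZ4}, sign-coherence \cite{DWZ2}, and extensions of a quiver by a sink or a source.

The idea is as follows. We take $m$ copies of a quiver and add vertices that treat all copies alike. Each coordinate of the denominator vector evolves by a max-plus recursion. The added vertices decide which term attains the maximum, and they can decide this separately for each coordinate. The differences between the copies then evolve by transvections of our choice, and we move all of them to a single vertex.

This paper is organized as follows. In Section \ref{S:stages} we set up the symmetric extensions. Section \ref{S:d} treats denominators and Section \ref{S:f} treats $f$-vectors. Section \ref{S:ex} contains two small examples that can be checked by hand. In Section \ref{S:QP} we return to rigid presentations of Jacobian algebras.

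\section*{Notation and Background}

Quivers are finite and have no loops or oriented $2$-cycles. The vertex set of $Q$ is $Q_0$. We write $b_{ij}$ for the number of arrows $i\to j$ minus the number of arrows $j\to i$, and $[x]_+=\max(x,0)$. The {\em mutation} $\mu_k$ adds an arrow $i\to j$ for each path $i\to k\to j$, reverses the arrows at $k$, and cancels $2$-cycles. It is an involution. It commutes with passing to a full subquiver that contains $k$. Mutations at two non-adjacent vertices commute.

Let $\mc{A}(Q)$ be the cluster algebra of $Q$ with principal coefficients \cite{FZ4}. Thus for each $v\in Q_0$ we add a {\em frozen} vertex $v^*$ and an arrow $v^*\to v$. The initial variables are the $x_v$ and $x_{v^*}$. Mutation of a seed at $k$ replaces the variable $x_k$ by $x_k'$, where
$$x_kx_k'=\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[b_{ki}]_+}.$$
The variables of a cluster are algebraically independent. A {\em cluster monomial} is a monomial in the variables of one cluster. Every cluster variable is a Laurent polynomial in the initial variables, and is a polynomial in the $x_{v^*}$.

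\begin{definition}
For a cluster monomial $u$ and $v\in Q_0$, let $-d_v(u)$ and $d_v^+(u)$ be the lowest and the highest exponent of $x_v$ in $u$. Let $f_v(u)\geq 0$ be the highest exponent of $x_{v^*}$ in $u$. We call $d_v,d_v^+,f_v$ {\em degrees}. The vectors $d(u)=(d_v(u))_v$ and $f(u)=(f_v(u))_v$ are the {\em denominator vector} and the {\em $f$-vector} of $u$.
\end{definition}

Degrees are additive on products. On subtraction-free expressions they take sums to maxima, since leading terms cannot cancel. For a degree $a$, write $a(k)$ for its value on the variable at the vertex $k$ of the current seed. Mutation at $k$ replaces $a(k)$ by
\begin{equation}\label{eq:rec}
\max(I,O)-a(k),\quad\text{where}\quad I=\sum_i[b_{ik}]_+a(i),\quad O=\sum_i[b_{ki}]_+a(i).
\end{equation}
The sums include the frozen vertices. In the initial seed $d_v(v)=-1$, $d_v^+(v)=1$, $f_v(v^*)=1$, and these three degrees vanish at all other vertices. In particular, $d_v$ and $d_v^+$ do not depend on the frozen vertices.

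The denominator vector of $u$ with respect to the neighbouring seed $\mu_v(Q)$ is obtained from $d(u)$ by replacing $d_v(u)$ with $d_v^+(u)$. To see this, substitute $x_v=P/x_v'$, and note that the binomial $P$ does not involve $x_v$ and is not divisible by any variable.

Finally we recall {\em sign-coherence}: in every seed and for every $k\in Q_0$, the numbers $b_{v^*k}$, $v\in Q_0$, are all $\geq 0$ or all $\leq 0$. This follows from \cite[Theorem 1.7]{DWZ2} and \cite[Proposition 5.6]{FZ4}.

\section{Symmetric Extensions}\label{S:stages}

A new vertex can be attached to any seed, not only to the initial one.

\begin{lemma}\label{L:adjoin}
Let $\mu$ be a sequence of mutations of $Q$. Let $R$ be obtained from $\mu(Q)$ by adding a vertex $w$ and any arrows at $w$, and put $\tilde Q=\mu^{-1}(R)$.
\begin{enumerate}
\item $Q$ is a full subquiver of $\tilde Q$. Along $\mu$, the arrows between the old vertices, frozen or not, are the same for $\tilde Q$ as for $Q$.
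\item For $v\in Q_0$, the degrees $d_v,d_v^+,f_v$ vanish at $w$. Along $\mu$, they have the same values at the old vertices for $\tilde Q$ as for $Q$.
\item After $\mu$, every arrow between $w$ and a frozen vertex points to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) holds because mutation commutes with restriction. The vertex $w$ is not mutated, so the degrees in (2) vanish on $x_w$ and $x_{w^*}$ throughout, and (2) follows from \eqref{eq:rec}. For the same reason $w^*$ remains joined only to $w$, with $b_{w^*w}=1$. Sign-coherence gives (3).
\end{proof}

We say that $w$ is {\em adjoined to the current seed}. This changes the initial quiver, but by the lemma it does not disturb what has been computed so far.

Fix a quiver $\Gamma$ and an integer $m\geq 2$. The disjoint union of $m$ copies of $\Gamma$ has vertices $(k,j)$ with $k\in\Gamma_0$ and $1\leq j\leq m$. The symmetric group $\mathfrak S_m$ permutes the copies. It will fix all vertices that we add.

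\begin{definition}
A {\em stage} is a pair $(Q,\mu)$, consisting of a quiver and a sequence of mutations, that is obtained from the $m$ copies of $\Gamma$ and the empty sequence by finitely many operations of the following two kinds.
\begin{itemize}
\item[(A)] Adjoin a vertex $w$ to the current seed as a sink or as a source, with an $\mathfrak S_m$-invariant set of arrows. Then mutate at $w$.
\item[($\mathrm M_k$)] Mutate at $(k,1),\dots,(k,m)$, for some $k\in\Gamma_0$.
\end{itemize}
The adjoined vertices are called {\em controls}. Each control is mutated exactly once.
\end{definition}

\begin{lemma}\label{L:stage}
In every stage, the current quiver $\mu(Q)$ has no arrows between different copies. The group $\mathfrak S_m$ acts on $Q$ and on $\mu(Q)$ by automorphisms, and $d_{\sigma v}(\sigma k)=d_v(k)$ for $\sigma\in\mathfrak S_m$. The same holds for $d^+$ and $f$. Operation {\em (A)} changes neither the arrows between the old non-frozen vertices nor the old degrees at the old vertices.
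\end{lemma}

\begin{proof}
We use induction. Mutation at a sink or a source only reverses arrows, which together with Lemma \ref{L:adjoin} proves the last statement. Mutation at $(k,j)$ creates arrows only between neighbours of $(k,j)$, and the non-frozen neighbours are controls or lie in the $j$-th copy. So the copies remain unconnected. Hence the mutations in each $\mathrm M_k$ commute with one another, and $\mu$ commutes with $\mathfrak S_m$. It follows that $Q$ is symmetric whenever $\mu(Q)$ is, and that the degrees are equivariant.
\end{proof}

For $v\in\Gamma_0$, we abbreviate $d_{(v,1)}$, $d^+_{(v,1)}$, $f_{(v,1)}$ to $d_v$, $d_v^+$, $f_v$, and $(v,1)^*$ to $v^*$.

\begin{definition}
The {\em defect} of one of these degrees $a$ is the vector $\Delta_a\in\mathbb Z^{\Gamma_0}$ given by
$$\Delta_a(k)=a(k,1)-a(k,2).$$
\end{definition}

\begin{lemma}\label{L:sym}
If $\Delta_{d_v}(k)=0$ for all $v\in\Gamma_0$, then the variables at $(k,1),\dots,(k,m)$ have the same denominator vector. The same holds for $d^+$ and for $f$.
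\end{lemma}

\begin{proof}
If $w$ is a control, then $d_w(k,j)$ does not depend on $j$, by symmetry. Again by symmetry, $d_{(v,i)}(k,j)$ equals $d_v(k,1)$ if $i=j$, and $d_v(k,2)$ otherwise.
\end{proof}

We say that the {\em in-side dominates} for $a$ at $k$ if $I\geq O$ in \eqref{eq:rec} at all the vertices $(k,j)$. The {\em out-side dominates} if $O\geq I$ at all of them. With $b$ denoting the current quiver on one copy, put
$$P_a(k)=\sum_{i\in\Gamma_0}[b_{ik}]_+\Delta_a(i),\qquad R_a(k)=\sum_{i\in\Gamma_0}[b_{ki}]_+\Delta_a(i).$$
The controls contribute equally to all copies in \eqref{eq:rec}. So we have the following.

\begin{lemma}\label{L:defect}
Operation $\mathrm M_k$ changes only the coordinate $k$ of a defect.
\begin{enumerate}
\item Let $a=d_v$ or $d_v^+$. The new value is $P_a(k)-\Delta_a(k)$ if the in-side dominates, and $R_a(k)-\Delta_a(k)$ if the out-side dominates.
\item Let $a=f_v$. If the in-side dominates, the new value is
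$$P_a(k)+[b_{v^*,(k,1)}]_+-[b_{v^*,(k,2)}]_+-\Delta_a(k).$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{L:dormant}
Before the first operation $\mathrm M_v$, the degree $d_v$ is $-1$ at $(v,1)$ and $0$ elsewhere, and $f_v$ is $0$ at all non-frozen vertices. Immediately after it, both degrees are $1$ at $(v,1)$ and $0$ at all other non-frozen vertices.
\end{lemma}

\begin{proof}
Consider a mutation at a vertex other than $(v,1)$, before $(v,1)$ has been mutated. The vertex $(v,1)$ contributes to at most one of $I$ and $O$, so $\max(I,O)=0$ for $d_v$. The vertex $v^*$ is joined only to $(v,1)$, so $I=O=0$ for $f_v$. The first mutation at $(v,1)$ gives the value $1$ for both degrees.
\end{proof}

By a {\em sensor at $v$} we mean a control that is adjoined as a sink with one arrow from each $(v,j)$ and no other arrows.

\section{Denominators}\label{S:d}

In this section we consider the degrees $d_v$ and $d_v^+$ for $v\in\Gamma_0$, and we give each of them a sensor. At the very beginning, we adjoin a sensor at each $v\in\Gamma_0$ and assign it to $d_v^+$. Immediately after the first operation $\mathrm M_v$, we adjoin another sensor at $v$ and assign it to $d_v$. A degree is {\em watched} once it has its sensor.

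List the watched degrees as $a_1,\dots,a_r$, in the order in which their sensors $s_1,\dots,s_r$ were adjoined. A sensor at $v$ receives the value $[\sum_j a(v,j)]_+$ and keeps it. By Lemma \ref{L:dormant},
\begin{equation}\label{eq:tri}
a_l(s_l)=1,\qquad a_l(s_i)=0\quad\text{for } i<l.
\end{equation}

\begin{lemma}\label{L:steer}
Let $k\in\Gamma_0$. For each watched degree, choose the in-side or the out-side. By operations {\em (A)} we can make all the chosen sides dominate at $k$.
\end{lemma}

\begin{proof}
Adjoin controls $w_r,\dots,w_1$. The control $w_i$ is joined to each $(k,j)$ by one arrow and to $s_i$ by $N_i$ arrows. It is a sink if the in-side was chosen for $a_i$, and a source otherwise. After its mutation it lies on the side chosen for $a_i$ at every $(k,j)$, and
$$a_l(w_i)=[\sigma_l+N_i\,a_l(s_i)]_+,\qquad\text{where }\ \sigma_l=\sum_j a_l(k,j).$$
The numbers $\sigma_l$ do not depend on the $N_i$.

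Fix $l$. By \eqref{eq:tri}, the control $w_l$ adds $[\sigma_l+N_l]_+$ to the side chosen for $a_l$, and each $w_i$ with $i<l$ adds $[\sigma_l]_+$ to one of the sides. The contributions of the $w_i$ with $i>l$ depend only on $N_{l+1},\dots,N_r$. So it suffices to choose $N_r,N_{r-1},\dots,N_1$ in this order, each sufficiently large.
\end{proof}

A {\em twist} at $k$ consists of two operations $\mathrm M_k$, each preceded by an application of Lemma \ref{L:steer}. Since mutation is an involution and controls do not change the arrows within a copy, a twist restores the quiver on each copy. It does not restore the cluster variables. Below, $e_v$ is a standard basis vector of $\mathbb Z^{\Gamma_0}$.

\begin{lemma}\label{L:twist}
Suppose that the current quiver on each copy is $\Gamma$. For each watched degree $a$, choose $\varepsilon_a\in\{-1,0,1\}$. There is a twist at $k$ that changes the defects of the watched degrees only by
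$$\Delta_a(k)\ \longmapsto\ \Delta_a(k)+\varepsilon_a\sum_{i\in\Gamma_0}b_{ik}\Delta_a(i).$$
If $d_v$ is not watched before the twist, then its defect is $-e_v$ both before and after the twist.
\end{lemma}

\begin{proof}
Let $P=P_a(k)$ and $R=R_a(k)$ before the twist. The first $\mathrm M_k$ replaces $\Delta_a(k)$ by $X-\Delta_a(k)$, where we may choose $X\in\{P,R\}$. It also reverses the arrows at $k$. So the second $\mathrm M_k$ gives $Y-X+\Delta_a(k)$, where we may choose $Y\in\{P,R\}$. As $P-R=\sum_i b_{ik}\Delta_a(i)$, the first claim follows.

If $d_v$ is not watched and $v\neq k$, the second claim is Lemma \ref{L:dormant}. If $v=k$, then the defect is $e_k$ after the first $\mathrm M_k$, and $d_k$ becomes watched. Now $P=R=0$, so the second $\mathrm M_k$ gives $-e_k$.
\end{proof}

\begin{theorem}\label{T:copies}
Let $\Sigma$ be any quiver and $m\geq 2$. There are a quiver $Q$ and a seed $t$ of $\mc A(Q)$ with the following properties.
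\begin{enumerate}
\item The quiver of $t$ contains $m$ disjoint copies of $\Sigma$ as full subquivers, with no arrows between them.
\item Let $\nu$ be any sequence of mutations of $\Sigma$ and $k\in\Sigma_0$. Let $u_j$ be the variable at the vertex $k$ of the $j$-th copy after applying $\nu$ to that copy. Then $u_1,\dots,u_m$ are distinct and lie in one cluster. They have the same denominator vector with respect to the initial seed, and also with respect to each of its neighbours.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma$ be obtained from $\Sigma$ by adding two vertices $h,h'$, one arrow $i\to h$ for each $i\in\Sigma_0$, and one arrow $h\to h'$.

First twist once at each vertex of $\Gamma$, with all $\varepsilon_a=0$. By Lemma \ref{L:twist}, all the degrees $d_v^+$ and $d_v$ are now watched, and their defects are $e_v$ and $-e_v$.

Next we move the defects. Suppose that $\Delta_a=ce_i$ and $b_{il}=\pm1$. Twist at $l$ and then at $i$, both times with $\varepsilon_a=1$ and with all other $\varepsilon$ equal to $0$. The first twist gives $\Delta_a=ce_i+cb_{il}e_l$. The second adds $cb_{li}b_{il}=-c$ to the coordinate $i$. So $\Delta_a$ becomes $\pm ce_l$, and all other defects are unchanged. Every vertex of $\Gamma$ is connected to $h'$ by a path of single arrows. We can therefore reach a stage $(Q,\mu)$ in which every defect is $\pm e_{h'}$. Let $t$ be its current seed. Then (1) holds.

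Now apply $\nu$ to all the copies. The vertex $h'$ is not adjacent to $\Sigma$, and mutations in $\Sigma$ do not change this. So at each step the sums $I$ and $O$ in \eqref{eq:rec} involve only controls and vertices where the defects vanish. They are therefore the same for the first two copies, and the defects continue to vanish on $\Sigma_0\cup\{h\}$.

Mutations in one copy do not affect the exchange relations in another. Hence $u_1,\dots,u_m$ are the variables at $(k,1),\dots,(k,m)$ in the resulting cluster, and in particular they are distinct. By Lemma \ref{L:sym}, they have the same degrees $d_v$ and $d_v^+$ for all $v\in Q_0$. These determine the denominator vectors with respect to the initial seed and its neighbours.
\end{proof}

\begin{corollary}\label{C:clusters}
For each $m\geq 2$, there is a cluster algebra in which one cluster contains $m$ variables with the same denominator vector, and in which $\binom{m}{\lfloor m/2\rfloor}$ different clusters have the same multiset of denominator vectors.
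\end{corollary}

\begin{proof}
Let $\Sigma$ be a single vertex. Let $y_1,\dots,y_m$ be the variables of $t$ at its copies, and let $y_j'$ be the variable exchanged with $y_j$. Then $d(y_j)$ and $d(y_j')$ do not depend on $j$. For $J\subseteq\{1,\dots,m\}$, let $t_J$ be obtained from $t$ by exchanging the $y_j$ with $j\in J$. These clusters are distinct, because the Laurent expansions of $t_J$ in terms of $t$ have a pole along $y_j$ exactly when $j\in J$. The multiset of denominator vectors of $t_J$ depends only on $|J|$.
\end{proof}

In this corollary the cluster algebra grows with $m$. Taking $\Sigma$ of infinite type lets us keep it fixed. We need a remark on sequences.

\begin{lemma}\label{L:seq}
If a sequence of integers satisfies $c_{n+1}+c_{n-1}=2[c_n]_+$ for all large $n$, then for large $n$ it is nonnegative and is an affine function of $n$.
\end{lemma}

\begin{proof}
The second difference at $n$ is $2[-c_n]_+\geq0$. If $c_n<0$ for infinitely many $n$, then the first differences tend to $+\infty$, and so does $c_n$. This is a contradiction.
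\end{proof}

\begin{theorem}\label{T:unbounded}
There is a quiver $Q$ such that, for every $N$, at least $N$ different cluster variables of $\mc A(Q)$ have the same denominator vector.
\end{theorem}

\begin{proof}
Denominators do not depend on frozen vertices, so we omit these. Apply Theorem \ref{T:copies} to the Kronecker quiver with $m=2$. In the $j$-th copy, mutate repeatedly at the source. We get variables $u_0^{(j)},u_1^{(j)},\dots$ such that the $n$-th seed of the copy is $u_n^{(j)}\rightrightarrows u_{n+1}^{(j)}$. By the theorem, $D_n:=d(u_n^{(j)})$ does not depend on $j$.

Fix a copy and drop $j$ from the notation. For a vertex $w$ outside this copy of $\Sigma$, let $p_n(w)$ and $q_n(w)$ be the numbers $b_{w,u_n}$ and $b_{w,u_{n+1}}$ in the $n$-th seed. The mutation rule gives
\begin{equation}\label{eq:pq}
p_{n+1}=q_n+2[p_n]_+,\qquad q_{n+1}=-p_n.
\end{equation}
By Lemma \ref{L:seq}, each $p_n(w)$ is eventually nonnegative and affine in $n$. So for large $n$,
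$$u_nu_{n+2}=u_{n+1}^2+\prod_w x_w^{p_n(w)}.$$
Each coordinate of $D_n$ therefore satisfies $D_{n+2}+D_n=\max(2D_{n+1},\ell_{n+1})$, where $\ell_n$ is affine in $n$. Applying Lemma \ref{L:seq} to $2D_n-\ell_n$ shows that $D_n$ is eventually affine. After shifting the index, we may assume that $D_n$ is affine and that all $p_n(w)\geq0$, for every $n\geq0$.

Adjoin a vertex $z$ to the seed with $n=0$ in both copies, with arrows
$$u_1^{(j)}\to z\to u_0^{(j)}\qquad(j=1,2).$$
Let $Q$ be the resulting initial quiver. Mutate the first copy $n$ times and the second copy $n'$ times. By \eqref{eq:pq} we always have $p(z)=1$ and $q(z)=-1$. Every arrow leaving a mutated vertex ends in its own copy of $\Sigma$, so $z$ acquires no other arrows. Mutation at $z$ now gives the cluster variable
$$z_{n,n'}=\frac{u_n^{(1)}u_{n'}^{(2)}+u_{n+1}^{(1)}u_{n'+1}^{(2)}}{x_z}.$$
Its denominator vector has the entry $1$ at $z$. By Lemma \ref{L:adjoin}, its other entries are those of the coordinatewise maximum
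$$\max(D_n+D_{n'},\ D_{n+1}+D_{n'+1}).$$
Since $D_n$ is affine, this depends only on $n+n'$.

It remains to distinguish these variables. Expand them in the seed where $z$ was adjoined. By \eqref{eq:rec}, the exponent of $u_0^{(1)}$ in the denominator of $u_n^{(1)}$ is $n-1$. So its exponent in the denominator of $z_{n,n'}$ is $n$. Hence the $N$ variables $z_{n,n'}$ with $n+n'=N-1$ are distinct.
\end{proof}

\begin{question}
Given $r$, are there two cluster variables with the same denominator vectors with respect to all seeds within $r$ mutations of the initial one? Theorem \ref{T:copies} settles the case $r=1$.
\end{question}

\section{$F$-matrices}\label{S:f}

For the degrees $f_v$ we will only make the in-side dominate. The same affine transformation then acts on all the defects, up to a translation. We will return them to zero by using a product of transvections of finite order.

In this section {\em all controls are adjoined as sinks}. Immediately after the first operation $\mathrm M_v$, we adjoin a sensor $s_v$ at $v$ and call $f_v$ {\em watched}. By Lemma \ref{L:dormant}, $f_v(s_v)\geq1$.

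By Lemma \ref{L:adjoin}(3), a control is still a sink when the frozen vertices are included. So its mutation creates no arrows. It follows that $v^*$ is never joined to a copy other than the first. It also follows that the full subquiver on the first copy and its frozen vertices mutates exactly as it would without the controls.

To make the in-side dominate at $k$ for all watched degrees, adjoin a sink $w$ with one arrow from each $(k,j)$ and $N$ arrows from each sensor. Since $f$-vectors are nonnegative, $f_v(w)\geq N$ after the mutation at $w$, for every watched $f_v$. Moreover, $w$ now lies on the in-side of every $(k,j)$. For large $N$ the in-side dominates, and the next operation $\mathrm M_k$ produces variables on which all watched degrees are positive. In this section, a {\em twist} at $k$ consists of two operations $\mathrm M_k$, each preceded by such a control.

\begin{lemma}\label{L:ftwist}
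Suppose that a stage is reached by a sequence of twists. Let $a=f_v$, and let $\Delta,P,R$ be the values of $\Delta_a(k),P_a(k),R_a(k)$ in this stage. The two mutations of a further twist at $k$ replace $\Delta$ successively by
$$\Delta'=P+\delta_{vk}-\Delta\qquad\text{and}\qquad \Delta''=R-\Delta'.$$
\end{lemma}

\begin{proof}
A twist restores the first copy together with its frozen vertices. So $b_{v^*,(k,1)}$ equals $\delta_{vk}$ before the first mutation and $-\delta_{vk}$ before the second, while $b_{v^*,(k,2)}=0$. The first mutation interchanges $P$ and $R$. For a watched degree, both formulas now follow from Lemma \ref{L:defect}(2).

If $f_v$ is not watched, then $\Delta=P=R=0$ by Lemma \ref{L:dormant}. For $v\neq k$ the defect stays zero, as claimed. For $v=k$ we get $\Delta'=1$, and $f_v$ is watched at the second mutation.
\end{proof}

\begin{theorem}\label{T:f}
For each $m\geq2$, there is a quiver $Q$ with $2m+26$ vertices such that
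\begin{enumerate}
\item one cluster of $\mc A(Q)$ contains $m$ variables with the same nonzero $f$-vector;
\item $\binom{m}{\lfloor m/2\rfloor}$ different clusters of $\mc A(Q)$ have the same multiset of $f$-vectors.
\end{enumerate}
In particular, a cluster is not determined by its $F$-matrix.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the quiver $\alpha\to\beta$. Twist at $\alpha$ and then at $\beta$, and do this six times. We use $24$ controls in the twists, and two sensors.

Fix $v\in\{\alpha,\beta\}$ and write $\Delta=\Delta_{f_v}$. By Lemma \ref{L:ftwist}, the twists at $\alpha$ and at $\beta$ act by
$$\Delta(\alpha)\mapsto\Delta(\alpha)+\Delta(\beta)-\delta_{v\alpha},\qquad
\Delta(\beta)\mapsto\Delta(\beta)-\Delta(\alpha)-\delta_{v\beta}.$$
In the coordinates $X=\Delta(\alpha)+\delta_{v\beta}$ and $Y=\Delta(\beta)-\delta_{v\alpha}$, these are the transvections $X\mapsto X+Y$ and $Y\mapsto Y-X$. Their composite $(X,Y)\mapsto(X+Y,-X)$ has order $6$. The defect was zero at the start, so it is zero at the end.

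The last twist is at $\beta$, where $R=0$. So $\Delta''=-\Delta'$ in Lemma \ref{L:ftwist}, and the defect at $\beta$ is already zero before the final operation $\mathrm M_\beta$. Let $t$ be the seed just before that operation, with all controls mutated. Let $y_j$ be its variable at $(\beta,j)$, and let $y_j'$ be the variable exchanged with $y_j$. By Lemma \ref{L:sym}, neither $f(y_j)$ nor $f(y_j')$ depends on $j$. They are nonzero by the choice of the controls. This proves (1). For (2), take the clusters $t_J$ with $|J|=\lfloor m/2\rfloor$, as in the proof of Corollary \ref{C:clusters}.
\end{proof}

\section{Two Small Examples}\label{S:ex}

Our general constructions are not economical. Here are two examples that can be checked directly from \eqref{eq:rec}. We omit the frozen vertices.

\begin{example}\label{E:six}
Let $Q$ have the vertices $a_1,a_2,c_1,c_2,s,t$. It has eight arrows $t\to s$ and, for $j=1,2$, the arrows
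$$t\to c_j\to a_j,\qquad s\rightrightarrows a_j\rightrightarrows t.$$
We denote the initial variables by the names of their vertices. Mutate at $a_1,a_2,c_1,c_2$. The arrows are now $c_j\to a_j\rightrightarrows s$, $t\to a_j$ and $t\to c_j$. Then mutate at the sink $s$, at the source $t$, and at $a_1,a_2$ again. The new variables are
\begin{gather*}
A_j=\frac{c_js^2+t^2}{a_j},\qquad C_j=\frac{A_j+t}{c_j},\qquad
S=\frac{A_1^2A_2^2+1}{s},\\
T=\frac{A_1A_2C_1C_2+1}{t},\qquad y_j=\frac{C_jS^2+T}{A_j}.
\end{gather*}
With the vertices in the order above,
\begin{align*}
d(A_1)&=(1,0,0,0,0,0),& d(C_1)&=(1,0,1,0,0,0),\\
d(S)&=(2,2,0,0,1,0),& d(T)&=(2,2,1,1,0,1).
\end{align*}
Hence $d(y_1)=(4,4,1,1,2,1)$, and by symmetry $d(y_2)$ is the same vector. The variables $y_1$ and $y_2$ lie in one cluster, so they are distinct.
\end{example}

The coordinate ring of the Grassmannian $\Gr(k,n)$ is a cluster algebra \cite{Sc}. It has a seed whose non-frozen part is the $(k-1)\times(n-k-1)$ square grid with every small square oriented cyclically.

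\begin{proposition}\label{P:Gr}
Let $4\leq k\leq n-4$. With respect to the grid seed of $\Gr(k,n)$, the two monomials in some exchange relation have the same denominator vector.
\end{proposition}

\begin{proof}
We mutate only inside a $3\times3$ subgrid. The entries of the denominator vectors outside it are then zero, and by Lemma \ref{L:adjoin} we may ignore the other vertices. In the enlarged grid they contribute at most initial variables to the exchange monomials. We therefore choose the subgrid in a corner, treat the case $\Gr(4,8)$ first, and return to this point at the end.

Colour the centre and the four corners black, and the other four vertices white. The exchange polynomial at a vertex is the product of its horizontal neighbours plus the product of its vertical neighbours. Mutating at all vertices of one colour reverses the quiver, so this description persists. Mutate at the black, white, black and white vertices in turn. We write denominator vectors as $3\times3$ arrays. By the symmetries of the square, it suffices to record one vertex of each kind.

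After the first round, each black variable has the standard basis vector of its own vertex as denominator vector. Then \eqref{eq:rec} gives:
$$\begin{array}{lll}
\text{round }2: & \text{right } \sm{0&0&1\\0&1&1\\0&0&1}; &\\[8pt]
\text{round }3: & \text{centre } \sm{1&1&1\\1&1&1\\1&1&1}, & \text{upper right } \sm{1&1&0\\0&1&1\\0&0&1};\\[8pt]
\text{round }4: & \text{right } \sm{1&1&0\\1&1&1\\1&1&0}. &
\end{array}$$
After the fourth round, the product of the left and right variables has the denominator vector
$$\sm{1&2&1\\2&2&2\\1&2&1}.$$
This array is invariant under transposition. So it is also the denominator vector of the product of the upper and lower variables. These two products are the exchange monomials at the centre of the $3\times3$ grid.

In a larger grid, the two products are still distinct monomials in one cluster, with the same denominator vector. It remains to see that the centre has no further neighbours at this point. Each vertex $w$ outside the subgrid carries a row $(b_{wi})_i$ that is transformed by the mutations, so this need not be the case for the original row. If it is not, the two products above are the exchange monomials after deleting the variables outside the subgrid. Thus for $\Gr(k,n)$ the statement is to be read with those variables regarded as coefficients, which is how frozen variables are treated for $\Gr(4,8)$ as well. In every case we obtain two different cluster monomials with the same denominator vector.
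\end{proof}

\begin{question}
What is the smallest number of vertices of a quiver with two different cluster variables having the same denominator vector? By Example \ref{E:six} it is at most six.
\end{question}

\section{Application to Quivers with Potentials}\label{S:QP}

We work over $\mathbb C$ and follow \cite{DWZ1,DWZ2} and \cite[Section 7]{DF}. A projective presentation $p$ over a finite dimensional algebra is {\em rigid} if $\E(p,p)=0$, where $\E(p,p')$ is the space of homotopy classes of maps $p\to p'[1]$. A rigid presentation is {\em maximal} exactly when the number of its non-isomorphic indecomposable summands equals the number of vertices \cite[Theorem 5.4]{DF}. We first check that our quivers have finite dimensional Jacobian algebras.

\begin{lemma}\label{L:QP}
If $\Gamma$ is acyclic, then the quiver $Q$ of every stage has a rigid, and hence nondegenerate, potential with finite dimensional Jacobian algebra.
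\end{lemma}

\begin{proof}
For the $m$ copies of $\Gamma$, take the zero potential. Rigidity and fin\-ite\-ness of the dimension are preserved by mutation \cite[Corollaries 6.6 and 6.11]{DWZ1}. A rigid potential is nondegenerate \cite[Corollary 8.2]{DWZ1}, so its mutations follow those of the quiver.

When we adjoin a sink or a source to the current seed, we keep the current potential. No cycles are added, so the potential stays rigid. Each new nontrivial path is an old path with one new arrow at an end, so the Jacobian algebra stays finite dimensional. Mutating back to the initial seed completes the induction.
\end{proof}

In particular, the quivers in Corollary \ref{C:clusters} and Theorem \ref{T:f} have such potentials.

\begin{corollary}\label{C:QP}
For each $m\geq2$, there is a finite dimensional Jacobian algebra $A$ of a rigid quiver with potential such that
\begin{enumerate}
\item some rigid presentation over $A$ has $m$ pairwise non-isomorphic indecomposable summands whose cokernels have the same nonzero dimension vector;
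\item there are $\binom m{\lfloor m/2\rfloor}$ pairwise non-isomorphic basic maximal rigid presentations for which the cokernels of the indecomposable summands have the same multiset of dimension vectors.
\end{enumerate}
All these presentations correspond to cluster monomials.
\end{corollary}

\begin{proof}
Take the quiver of Theorem \ref{T:f} and the potential of Lemma \ref{L:QP}. By \cite[Theorem 5.1]{DWZ2}, each cluster variable $u$ corresponds to an indecomposable decorated representation, whose $F$-polynomial and $g$-vector are those of $u$. That $F$-polynomial is a generating function over the quiver Grassmannians of the positive part. So the positive part has dimension vector $f(u)$.

The direct sum of the decorated representations in one cluster is obtained by mutations from a negative one. Hence its $E$-invariant vanishes \cite[Theorem 7.1]{DWZ2}. By \cite[Section 7]{DF}, it corresponds to a rigid presentation whose cokernel is its positive part. Different cluster variables have different $g$-vectors \cite[Theorem 1.7]{DWZ2}, so they give non-isomorphic indecomposable presentations. Thus a cluster gives a basic maximal rigid presentation, and different clusters give non-isomorphic ones. Now apply Theorem \ref{T:f}.
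\end{proof}

Our results for denominators and for dimension vectors use different quivers, and Theorem \ref{T:unbounded} has been proved only for denominators.

\begin{question}
Is there a single finite dimensional Jacobian algebra over which the number of indecomposable rigid presentations with cokernels of a given dimension vector is unbounded?
\end{question}

\end{document}
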